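\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{theorem*}{Theorem}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title[Braid groups and exact Lagrangians]{Braid groups and the classification\\ of exact Lagrangians in ALE spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ritter showed that closed exact Lagrangians in ALE spaces are spheres.
We classify them up to Hamiltonian isotopy: each is the image of a
core sphere under a product of Dehn twists in the core spheres, and
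two of them are isotopic exactly when their Dehn twists are. We also
prove that the compactly supported symplectic mapping class group is
the braid group of the Dynkin diagram. For type $A$ this is due to
Evans and Wu; we treat $D_n$, $E_6$, $E_7$ and $E_8$.

The main step deforms a loop of almost complex structures without
compact curves into a loop of algebraic surfaces, by a Zariski--van
Kampen argument for pseudoholomorphic curves.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{ALE spaces} associated to a finite subgroup
$\Gamma\subset SU(2)$ are the hyperk\"ahler $4$-manifolds asymptotic
to $\C^2/\Gamma$ which were constructed by Kronheimer
\cite{Kronheimer}. As in Ritter \cite{Ritter}, we study them as exact
symplectic manifolds. For us the ALE space of type $\Gamma$ is
therefore the Liouville manifold $\widehat M$ obtained by completing
the Milnor fibre of $\C^2/\Gamma$, or equivalently the plumbing of
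copies of $T^*S^2$ along the $ADE$ Dynkin diagram of $\Gamma$.

Let $L_1,\dots,L_n$ be the core spheres of the plumbing, and let $B$
be the braid group of the diagram, with generators
$\sigma_1,\dots,\sigma_n$. The monodromy of the semi-universal
deformation of the singularity is a homomorphism
$$\rho: B\to\pi_0\Symp_c(\widehat M),\qquad \sigma_i\mapsto\tau_{L_i},$$
where $\tau_L$ is the Dehn twist in $L$ and $\Symp_c$ is the group of
compactly supported symplectomorphisms. The spheres $\rho(\beta)(L_1)$,
for $\beta\in B$, are the \emph{vanishing cycles}.

The main theorem of \cite{Ritter} says that every closed exact
Lagrangian in $\widehat M$ is a sphere. (Lagrangians will always be
connected.) It leaves open how these spheres can be embedded.
\\[2mm]
\textbf{Question.} \emph{What are the closed exact Lagrangians in an
ALE space, up to Hamiltonian isotopy?}\\[2mm]
\indent For $T^*S^2$ the answer is due to Hind \cite{Hind}, and the
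group $\Symp_c$ was computed by Seidel \cite{Seidel1}. For type $A_n$,
Evans \cite{Evans} and Wu \cite{Wu} proved that $\rho$ is an
isomorphism, and Wu proved that Lagrangian spheres are isotopic to
vanishing cycles. We answer the question in all types.

\begin{theorem*}
Every closed exact Lagrangian in an ALE space is Hamiltonian isotopic
to a vanishing cycle. The map $L\mapsto\rho^{-1}(\tau_L)$ is a
bijection from the Hamiltonian isotopy classes of closed exact
Lagrangians to the conjugacy class of $\sigma_1$ in $B$.
\end{theorem*}

The statement does not extend to other isolated hypersurface
singularities of this dimension, whose Milnor fibres all contain exact
tori (Keating \cite{Keating}). We deduce it from the following result.

\begin{theorem*}
For every ALE space, $\rho:B\to\pi_0\Symp_c(\widehat M)$ is an
isomorphism.
\end{theorem*}

Injectivity is known, by Khovanov--Seidel \cite{KS} in type $A$ and by
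Brav--Thomas \cite{BT} in general. What is new is surjectivity in types
$D$ and $E$. In particular the monodromy splits for all simple surface
singularities, a case of a question of Keating--Smith--Wemyss
\cite{KSW}. Evans also shows that in type $A$ the components of
$\Symp_c(\widehat M)$ are contractible. We do not determine the higher
homotopy groups in types $D$ and $E$.

Among related results, Buck \cite{Buck} classified Lagrangian spheres
in Milnor fibres of cyclic quotient $T$-singularities, and Li--Li--Wu
\cite{LLW} computed the symplectic Torelli groups of closed positive
rational surfaces of types $A$ and $D$. The categorical counterpart of
our first theorem, that spherical objects form one braid group orbit up
to shift, was proved by Bapat--Deopurkar--Licata \cite{BDL}. We will
see that exact Lagrangians which are isomorphic in the Fukaya category
are Hamiltonian isotopic.

Our approach is to compactify the ALE space to a blow-up of $\C P^2$ at
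points lying on three concurrent lines. Compactifications with this
divisor at infinity are well known, see Ohta--Ono \cite{OO} and Hitchin
\cite{Hitchin}. We vary both the points and the almost complex
structure of the plane, and we discard the parameters for which there
is a closed holomorphic curve disjoint from the divisor at infinity.
Loops of the remaining parameters have a monodromy in
$\pi_0\Symp_c(\widehat M)$, and every mapping class arises in this way
up to an element of $\rho(B)$. It remains to make such a loop algebraic.

We do this by induction on the number of points. When the last point
slides along its line, the forbidden positions are the points where
certain exceptional spheres cross that line. These finitely many points
move continuously with the other parameters, so the argument of Zariski
and van Kampen applies. For $E_8$ there is one further kind of
forbidden position, coming from the highest root, which need not move
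in this way. We deal with it by sliding two points at once.

Several tools are borrowed. The passage between families of almost
complex structures and of symplectic forms, using inflation, follows
McDuff \cite{McDuff}. Moving blow-up points is closely related to the
ball-swapping of \cite{BLW,Wu}, and trading a Lagrangian sphere for a
symplectic one is the method of Li--Wu \cite{LW} and Borman--Li--Wu
\cite{BLW}.

The paper is organized as follows. Section \ref{S:compact} sets up the
compactification, and section \ref{S:curves} describes its holomorphic
curves. Section \ref{S:monodromy} defines the monodromy of a loop of
almost complex structures, and section \ref{S:loops} proves the
deformation theorem for such loops. Section \ref{S:rulings} collects
facts about rulings. The two theorems are proved in section
\ref{S:ALE}.

\section{Compactification of ALE spaces}\label{S:compact}

\subsection{Three concurrent lines}\label{S:lines}
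Until \ref{S:final} the type is $D_n$ with $n\geq4$, $E_6$, $E_7$ or
$E_8$, and correspondingly
$$(q,r)=(2,n-2),\quad(3,3),\quad(3,4),\quad(3,5).$$
Let $(F,J_0)$ be the blow-up of $\C P^2$ at a point $O$, with
exceptional curve $C$ and ruling $\pi:F\to C$. Fix three fibres
$\ell_1,\ell_2,\ell_3$ and put $D_0=C\cup\ell_1\cup\ell_2\cup\ell_3$.
The complement $F\setminus C$ is the total space of $\mathcal O(1)$. We
identify each $\ell_i\setminus C$ with $\C$, using vectors
$v_i\in\C^2$ which represent the three fibres and satisfy
$v_1+v_2+v_3=0$. A plane curve of degree $d$ which misses $O$ has an
equation $w^d+\lambda(v)w^{d-1}+\cdots=0$ with $\lambda$ linear. Hence
\begin{equation}\label{menelaus}
\text{its $3d$ intersection points with the $\ell_i$ have coordinates
summing to }0.
\end{equation}

For $0\leq k\leq r$, let $t=(t_{i,j})\in\C^{2+q+k}$ consist of two
points on $\ell_1$, $q$ points on $\ell_2$ and $k$ points on $\ell_3$.
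Let $X^k_t$ be obtained by blowing these up in turn, each on the proper
transform of its line. Points may coincide, and the $X^k_t$ form a
smooth family. We keep the names $C,\ell_i$ for the proper transforms
and call their union $D$. Their squares are $-1,-2,-q,-k$, and
$$c_1=2C+\ell_1+\ell_2+\ell_3.$$
Let $H$ be the class of a line, $f=H-C$ the fibre class, and $E_{i,j}$
the exceptional classes. We write $E_j=E_{3,j}$, and we omit the
superscript $k$ when $k=r$. Since $\frac12+\frac1q+\frac1r>1$, there is
an integral combination $D_+$ of the components of $D$, with positive
coefficients, which is positive on each component.

The orthogonal complement $Q^k$ of the components of $D$ consists of
the classes $dH-\sum m_{i,j}E_{i,j}$ with $\sum_jm_{i,j}=d$ for
$i=1,2,3$. It has the basis
\begin{equation}\label{simple}
H-E_{1,1}-E_{2,1}-E_{3,1},\qquad E_{i,j}-E_{i,j+1},
\end{equation}
where the first class is omitted if $k=0$. So $Q^k$ is a negative
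definite root lattice, and $Q=Q^r$ has type $\Gamma$. Let $W$ be the
Weyl group of $Q$, acting on $H_2$ by reflections.

\subsection{Almost complex structures}
Consider the almost complex structures on $F$ which equal $J_0$ near
$D_0$ and are tamed by some symplectic form, and let $\J$ be the path
component of $J_0$. Families are understood to be smooth and to equal
$J_0$ on a common neighbourhood of $D_0$. Put
$$Y^k=\J\times\C^{2+q+k}.$$
For $b=(J,t)\in Y^k$ we may blow up $J$ at the points $t$, and we call
the result $X^k_b$. It is tamed by a symplectic form which is
deformation equivalent to a K\"ahler form. We call $b$
\emph{algebraic} if $J=J_0$.

A \emph{curve} is the image of a non-constant holomorphic map from a
closed connected Riemann surface, and a \emph{cycle} is a sum of curves
with positive multiplicities. We use the standard theory of curves in
dimension four \cite{MS,Wendl}: positivity of intersections,
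adjunction, Gromov compactness and automatic transversality. We also
use that an embedded symplectic sphere of square $-1$, or of square $0$
with one point constraint, has Gromov--Witten invariant $1$.

A curve disjoint from $D$ will be called an \emph{inner curve}. Its
class lies in $Q^k$ and has $c_1=0$, so by adjunction it is an embedded
sphere whose class is a root. Distinct inner curves have linearly
independent classes, because they have positive areas and non-negative
mutual intersections in a negative definite lattice. Define
$$Y^k_0=\{b\in Y^k: X_b^k\text{ has no inner curve}\}.$$
Inner curves survive further blow-ups on $D$, so forgetting the last
point maps $Y_0^k$ to $Y_0^{k-1}$.

If $b=(J_0,t)$ has an inner curve in the class
$dH-\sum m_{i,j}E_{i,j}$, then \eqref{menelaus} gives
\begin{equation}\label{linear}
\textstyle\sum m_{i,j}t_{i,j}=0.
\end{equation}
So the set $T=\{t:(J_0,t)\in Y_0\}$ contains the complement of finitely
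many hyperplanes. Fix $t^0$ close to $0$, with coordinates linearly
independent over $\Q$. We use $(J_0,t^0)$ and its truncations as base
points, and put
$$X=X_{t^0},\qquad M=X\setminus D.$$

\subsection{The algebraic family}
\begin{lemma}\label{L:family}
There are closed $2$-forms $\omega_t$ on $X_t$ and diffeomorphisms
$\kappa_t:X\to X_t$, smooth in $t\in\C^{2+q+r}$ and with
$\kappa_{t^0}=\id$, which have the following properties.
\begin{enumerate}
\item $\omega_t$ is K\"ahler away from the inner curves, and the
components of $D$ meet orthogonally. On $X_t\setminus D$ we have
$\omega_t=dd^cu_t$, where $u_t\to+\infty$ along $D$.
\item $\kappa_t$ preserves each component of $D$. The form
$\kappa_t^*\omega_t$ is cohomologous to $\omega:=\omega_{t^0}$ and
equals $\omega$ near $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
For large $m$, both $D_+$ and $mD_++c_1$ are nef and big on each $X_t$.
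By the base point free theorem and Kawamata--Viehweg vanishing
\cite{KM}, the sections of a large multiple of $D_+$ form a free
$\C[t]$-module compatible with base change. They map the $X_t$ onto a
flat family of normal surfaces, contracting exactly the inner curves.
Choose a basis which is homogeneous for the $\C^*$-action scaling the
fibres of $\mathcal O(1)$, and pull back the Fubini--Study form.

By a $C^1$-small change of potential near the three nodes of $D$, we
make this form standard in fixed coordinates there. This gives (1). The
areas and normal bundles of the components of $D$ do not depend on $t$,
and the parameter space is contractible. So (2) follows from the
symplectic neighbourhood theorem with parameters.
\end{proof}

Let $\mathcal S$ be the space of symplectic forms on $X$ which are
cohomologous to $\omega$ and equal to $\omega$ near $D$. Since
$H^1(D;\R)=0$, the map $H^2_c(M;\R)\to H^2(X;\R)$ is injective. Given a
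loop $\omega_s$ in $\mathcal S$ based at $\omega$, Moser's argument
therefore yields an isotopy $\nu_s$, compactly supported in $M$, with
$\nu_s^*\omega_s=\omega$. The class
$[\nu_1^{-1}]\in\pi_0\Symp_c(M)$ depends only on the homotopy class of
the loop. We call it the \emph{monodromy}.

\begin{lemma}\label{L:milnor}
The Liouville completion of $(M,\omega)$ is $\widehat M$. The monodromy
of $\kappa_t^*\omega_t$ around any loop in $T$ lies in $\rho(B)$.
\end{lemma}
\begin{proof}
Let $V_t$ be the affine surface obtained from $X_t\setminus D$ by
contracting the inner curves. For $t=0$ the classes \eqref{simple} are
the inner curves, and the $\C^*$-action contracts $X_0\setminus D$ into
their union. So $V_0$ has one singular point, which is simple of type
$\Gamma$. Before the change at the nodes, $u_0$ is a multiple of
$\log(1+\sum|h_i|^2)$, where the $h_i$ are homogeneous functions of
positive weight which embed $V_0$. Thus $u_0$ has no critical point
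other than the singular point. The change at the nodes creates none,
because $u_0$ has logarithmic poles along $D$.

Hence for $|t|\ll\epsilon\ll1$ the function $u_t$ has no critical point
in $\{u_t\geq\epsilon\}$. By versality the family
$\{u_t\leq\epsilon\}\subset V_t$ is induced from the semi-universal
deformation, and for $t\in T$ its fibres are smooth. They are therefore
Milnor fibres. Here the choice of circle-invariant plurisubharmonic
function is immaterial, since any two are joined linearly. In both
descriptions the family is trivialized at infinity over a contractible
set of parameters, so the two monodromies agree. Finally, every loop in
$T$ can be made small by scaling.
\end{proof}

The Liouville flow shrinks any compact subset of $\widehat M$ into $M$.
So $M$ and $\widehat M$ have the same $\pi_0\Symp_c$ and the same
Hamiltonian isotopy classes of closed exact Lagrangians, and we work in
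$M$. The map $H_2(M)\to Q$ is an isometric embedding between root
lattices of the same type, hence an isomorphism. In particular
$\rho(B)$ acts on $H_2(X)$ through the whole of $W$.

\section{Holomorphic curves}\label{S:curves}

\subsection{Lines}
For $k<r$, let $\E^k$ be the finite set of classes $A\in H_2(X^k)$ with
$$A^2=-1,\qquad A\cdot C=A\cdot\ell_1=A\cdot\ell_2=0,\qquad A\cdot\ell_3=1.$$
Any class $A'$ with these four intersection numbers satisfies
\begin{equation}\label{square}
(A')^2\leq-1.
\end{equation}
Indeed, its projection to the span of the components of $D$ has square
$0$ if $q=2$ and $1/(6-k)$ if $q=3$, and $(A')^2$ is odd because
$c_1(A')=1$.

\begin{lemma}\label{L:noD}
A cycle in $X_b^k$ whose class $A$ lies in $Q^k$ or in $\E^k$ contains
no component of $D$.
\end{lemma}
\begin{proof}
Let $n_0C+\sum n_i\ell_i$ be the part supported on $D$. The rest meets
each component of $D$ non-negatively, so
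\begin{equation}\label{ineq}
n_0\geq n_1+n_2+n_3,\qquad 2n_1\geq n_0,\qquad qn_2\geq n_0,\qquad
kn_3\geq n_0-A\cdot\ell_3.
\end{equation}
It suffices to exclude $n_0>0$. In that case $n_1,n_2\geq1$, so
$n_0\geq2$ and $n_3\geq1$. The first three inequalities then force
$q=3$ and $n_0\geq6n_3$. The last one gives
$kn_3\geq6n_3-A\cdot\ell_3$. This is false if $A\cdot\ell_3=0$ and
$k\leq5$, and also if $A\cdot\ell_3=1$ and $k\leq4$.
\end{proof}

By Gromov compactness it follows that $Y_0^k$ is open in $Y^k$.

\begin{lemma}\label{L:line}
Let $A\in\E^k$ and $b\in Y^k$. Then $A$ is represented by a cycle in
$X_b^k$. All such cycles consist of one and the same embedded sphere,
together with inner curves. The sphere meets $D$ once, transversely, at
a point
$$z_A(b)\in\ell_3\setminus C=\C.$$
The function $z_A$ is continuous on $Y^k$ and smooth on $Y^k_0$.
\end{lemma}
\begin{proof}
By Lemma \ref{L:noD}, a cycle in class $A$ has exactly one component
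$A'$ which is not inner, and this has multiplicity one and $c_1(A')=1$.
By \eqref{square} and adjunction, $A'$ is an embedded sphere of square
$-1$.

At the algebraic base point, Riemann--Roch gives $\chi(A)=1$. Moreover
$h^2(A)=0$, since $-c_1-A$ is negative on the nef divisor $D_+$. So $A$
is effective. There are no inner curves, so $A$ is the class of an
exceptional sphere. It is therefore represented for every $b$.

Let $A',A''$ be the spheres in two such cycles. Then
$A'=A''+R_+-R_-$, where $R_\pm$ are sums of inner curves with no common
component. From $A'\cdot R_+\geq0$ we get $A''\cdot R_+\geq-R_+^2$, so
$(A''+R_+)^2\geq-1-R_+^2$. By \eqref{square} this forces $R_+=0$, and
likewise $R_-=0$. Thus $A'$ and $A''$ are homologous, and they coincide
because their square is negative. Continuity of $z_A$ now follows from
Gromov compactness, and smoothness from automatic transversality.
\end{proof}

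\subsection{Walls}
In type $E_8$, that is for $q=3$ and $k=5$, the highest root is
$$\theta=G-E_4-2E_5,\qquad\text{where }\;
G=6H-3\sum_jE_{1,j}-2\sum_jE_{2,j}-E_1-E_2-E_3.$$

\begin{lemma}\label{L:walls}
Let $b\in Y^{k-1}$ and $z\in\C$. Then $X^k_{(b,z)}$ has an inner curve
if and only if one of the following holds:
\begin{enumerate}
\item $X_b^{k-1}$ has an inner curve;
\item $z=z_A(b)$ for some $A\in\E^{k-1}$;
\item $(q,k)=(3,5)$ and there is an inner curve in class $\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (2) the proper transform of the sphere of Lemma \ref{L:line} is
inner. Conversely, let $\alpha$ be the class of an inner curve. The
number $\alpha\cdot E_k\geq0$ is the coefficient of $\alpha$ at one of
the simple roots \eqref{simple}, namely $E_{k-1}-E_k$ if $k>1$ and the
first one if $k=1$. This node of the diagram is minuscule, except for
$E_8$, where the only root with coefficient greater than $1$ is
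$\theta$. If $\alpha\cdot E_k=0$ we are in case (1). If
$\alpha\cdot E_k=1$, then $\alpha=A-E_k$ with $A\in\E^{k-1}$, and the
image of the curve in $X_b^{k-1}$ passes through $z$. This is case (2).
\end{proof}

\subsection{Conics and exceptional spheres}
Call an almost complex structure $J$ on $X$ \emph{admissible} if $D$ is
holomorphic and $J$ is tamed by a form deformation equivalent to
$\omega$.

\begin{lemma}\label{L:nef}
Let $J$ be admissible, and let $P$ be the class of an embedded
$\omega$-symplectic sphere of square zero. Suppose that $P$ is
non-negative on the components of $D$ and on the inner curves. Then $P$
is non-negative on all $J$-curves, and is represented by an embedded
$J$-sphere.
\end{lemma}
\begin{proof}
A curve $Z$ which is neither inner nor contained in $D$ has
$c_1(Z)\geq1$. By adjunction, either $Z^2\geq0$ or $Z$ is an
exceptional sphere. In the first case $P\cdot Z\geq0$ by the light cone
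lemma, since $b_2^+=1$. In the second case, the class of $Z$ is also
represented by a cycle for an $\omega$-tame structure which makes the
given sphere holomorphic. So again $P\cdot Z\geq0$.

Take a cycle in class $P$ through a point which lies on none of the
countably many curves of negative square. The component $Z$ through
this point has $Z^2\geq0$ and $P\cdot Z=0$, so it is a positive multiple
of $P$. The class $P$ is primitive, as $c_1(P)=2$ and $P^2=0$. Hence
$Z$ is the whole cycle, and it is an embedded sphere by adjunction.
\end{proof}

\begin{lemma}\label{L:exceptional}
Let $J$ be admissible, and let $\alpha=E_{1,1}-E_{1,2}$. If there is no
inner curve, then each $E_{i,j}$ is represented by an embedded
$J$-sphere which meets $D$ once, transversely, on $\ell_i\setminus C$.
If the only inner curve has class $\alpha$, the same holds for all
$(i,j)\neq(1,1)$.
\end{lemma}
\begin{proof}
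By Lemma \ref{L:nef}, $f$ is non-negative on all curves. Since
$f\cdot E_{i,j}=0$ and $f\cdot C=1$, a cycle in class $E_{i,j}$ does not
contain $C$. Since $C\cdot E_{i,j}=0$ it is then disjoint from $C$, so
it contains no component of $D$. Thus it has one component meeting $D$,
in a class $E_{i,j}-m\alpha$ with $m\geq0$, and $m=0$ if there is no
inner curve. Adjunction gives
$$-1\leq(E_{i,j}-m\alpha)^2=-1-2m\,E_{i,j}\cdot\alpha-2m^2.$$
For $(i,j)\neq(1,1)$ we have $E_{i,j}\cdot\alpha\geq0$, so $m=0$. The
component is an embedded sphere because equality holds.
\end{proof}

\subsection{Transversality}
\begin{lemma}\label{L:generic}
Let $b_s$, $s\in[0,1]$, be a based loop in $Y_0^k$, and let
$K\subset\C^m$ be compact, where $k+m\leq r$. After an arbitrarily small
perturbation of the almost complex structures for $0<s<1$, the set
$$\{(s,z)\in[0,1]\times K: X^{k+m}_{(b_s,z)}\text{ has at least $j$
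inner curves}\}$$
lies in a countable union of smooth images of manifolds of dimension at
most $1+2m-2j$, for each $j\geq1$. It is empty if this number is
negative.
\end{lemma}
\begin{proof}
The inner curves which are contracted in $F$ correspond to independent
coincidences among the blow-up points. Each coincidence is a condition
of codimension $2$ on $(s,z)$, and we stratify accordingly. By Lemma
\ref{L:noD} and Gromov compactness, the images in $F$ of the other inner
curves all leave a fixed neighbourhood of $D_0$. We perturb outside a
smaller neighbourhood. These curves are distinct embedded spheres of
index $-2$. So for $0<s<1$ the claim follows on each stratum from
transversality for simple curves \cite[Chapter 3]{MS}.

At $s=0,1$ the $j$ curves impose $j$ equations \eqref{linear}. These are
independent as equations for $z$, because the coordinates of the base
point are independent over $\Q$.
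\end{proof}

\section{Monodromy of almost complex structures}\label{S:monodromy}

\subsection{Exact taming forms}
An exact taming form on $M$ rules out inner curves. We need the
converse.

\begin{proposition}\label{P:taming}
For every $b=(J,t)\in Y_0$, the almost complex structure on $X$ pulled
back from $X_b$ by $\kappa_t$ is tamed by a form in $\mathcal S$.
\end{proposition}
\begin{proof}
We work on $X_b$. Let $P$ lie in the $W$-orbit of $H-E_{1,1}$. Since $W$
is realized by $\Symp_c(M)$, Lemma \ref{L:nef} applies to $P$. By
automatic transversality, a neighbourhood of the resulting sphere is
smoothly fibred by holomorphic spheres over a disc. Pull back a
non-negative compactly supported $2$-form of integral $1$ from the disc.
This gives a closed form $\eta_P$, Poincar\'e dual to $P$, which is
non-negative on complex lines.

The restrictions of the classes $P$ to $Q$ form a non-zero orbit in an
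irreducible representation of $W$. So they span the dual of
$Q\otimes\R$ with non-negative coefficients. By adding a non-negative
combination of the $\eta_P$ to any taming form, we obtain a taming form
$\Omega$ whose class vanishes on $Q$. Hence $\Omega=d\lambda$ on
$X_b\setminus D$.

Let $h:\R\to\R$ be convex, constant up to a large value and eventually
of slope $1$. Then $\Theta=dd^ch(u_t)$ extends over $D$ to a form
cohomologous to $\omega_t$. It is supported where $J=J_0$, it is
non-negative on complex lines, and it equals $\omega_t$ on a compact
neighbourhood $\mathcal N$ of $D$ on which $\omega_t$ is K\"ahler. Let
$\chi$ vanish near $D$ and equal $1$ outside $\mathcal N$. For small
$\delta>0$ the form $\Theta+\delta\,d(\chi\lambda)$ is taming
everywhere. Its pull-back by $\kappa_t$ lies in $\mathcal S$.
\end{proof}

\subsection{The monodromy map}
The forms in $\mathcal S$ which tame a given structure make up a convex
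set, and taming is an open condition. Using a partition of unity, any
compact family in $Y_0$ therefore determines a family of taming forms in
$\mathcal S$, uniquely up to homotopy. Taking the monodromy defines
$$\mu:\pi_1(Y_0)\to\pi_0\Symp_c(M).$$
For an algebraic loop we may use the forms $\kappa_t^*\omega_t$. So by
Lemma \ref{L:milnor}, $\mu$ sends algebraic loops into $\rho(B)$.

\section{Deformation of loops to algebraic loops}\label{S:loops}

\begin{theorem}\label{T:loops}
A based loop in $Y_0^k$ whose projection to $\J$ is contractible is
homotopic in $Y_0^k$ to an algebraic loop.
\end{theorem}

\subsection{Outline of the argument}\label{S:outline}
We use induction on $k$. For $k=0$ every class in $Q^0$ has degree zero,
so inner curves are contracted in $F$. Thus $Y_0^0$ is the product of
$\J$ with two configuration spaces, and the claim is clear.

Let $m=2$ if $(q,k)=(3,5)$, and $m=1$ otherwise. Write the loop as
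$\gamma(s)=(b_s,z_s)$, with $b_s\in Y_0^{k-m}$ and $z_s\in\C^m$. For a
compact convex set $K\subset\C^m$ define
$$U=\{(s,z)\in[0,1]\times K:(b_s,z)\in Y^k_0\},$$
and let $U_s$ be its slice at $s$. The slices $U_0=U_1$ consist of
algebraic points, and they are connected if $K$ has non-empty interior.
We will prove two statements.
\begin{enumerate}
\item[(I)] For every compact family $\mathcal B$ in $Y_0^{k-m}$ there is
a point $z_\infty\in\C^m$ with $(b,z_\infty)\in Y_0^k$ for all
$b\in\mathcal B$.
\item[(II)] There are arbitrarily large $K$ such that, after an
arbitrarily small perturbation of $b_s$, the map
$\pi_1(U_0)\to\pi_1(U)$ is surjective.
\end{enumerate}

These imply the theorem. By induction there is a homotopy from the loop
$b_s$ to an algebraic one. Apply (I) to this homotopy. Then the loop
$\gamma_\infty(s)=(b_s,z_\infty)$ is homotopic to an algebraic loop.
Choose an algebraic path $c$ from $(b_0,z_0)$ to $(b_0,z_\infty)$ with
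$b_0$ fixed. The loop $\gamma\,c\,\gamma_\infty^{-1}c^{-1}$ is the image
of a loop in $U$ if $K$ is large, and a small perturbation of $b_s$ does
not change its homotopy class. By (II) it is homotopic to an algebraic
loop. Hence so is $\gamma$.

\subsection{Sliding one point}
Let $m=1$. By Lemma \ref{L:walls}, the forbidden values of $z$ are the
finitely many points $z_A(b)$. They are bounded on compact families,
which proves (I). Let $K$ be a disc containing all the $z_A(b_s)$ in its
interior. If $z_A(b_s)=z_{A'}(b_s)$ with $A\neq A'$, then at this point
there are two inner curves, in the classes $A-E_k$ and $A'-E_k$. By
Lemma \ref{L:generic} this does not happen after a perturbation. So $U$
is the complement of a braid, and (II) follows.

\subsection{The walls in type $E_8$}
From now on $m=2$. We write points of $Y^5$ as $(b,x,y)$, and we assume
$b\in Y_0^3$. The number of inner curves is symmetric in $x$ and $y$,
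because blow-ups at distinct points commute. The class $G-2E_4$ lies in
$\E^4$, and we put
$$g(b,x)=z_{G-2E_4}(b,x).$$
An inner curve in class $\theta$ forces $x\neq y$. For if $x=y$, then
$E_4-E_5$ is an inner curve, whereas $(E_4-E_5)\cdot\theta=-1$. So we
may reverse the order of the last two blow-ups. Lemma \ref{L:walls} then
shows that the forbidden set is the union of
\begin{itemize}
\item the \emph{vertical walls} $\{x=z_A(b)\}$, for $A\in\E^3$;
\item the \emph{graphs} $\{y=z_A(b,x)\}$, for $A\in\E^4$;
\item the wall $Z=\{x=g(b,y)\}$.
\end{itemize}
The mirror image $Z'=\{y=g(b,x)\}$ of $Z$ is one of the graphs. The
difficulty is that $Z$ need not be a graph over $(b,x)$, as $g(b,\cdot)$
need not be injective. It is one near infinity.

\begin{lemma}\label{L:infinity}
For $b$ in a compact family in $Y_0^3$ and $|y|$ sufficiently large,
$$g(b,y)=-2y-3\sum_jt_{1,j}-2\sum_jt_{2,j}-\sum_{j\leq3}t_{3,j}.$$
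\end{lemma}
\begin{proof}
For large $|y|$ we have $(b,y)\in Y_0^4$. So the class $G-2E_4$ is
represented by a sphere, whose image $S_y\subset X_b^3$ has class $G$
and multiplicity $2$ at $y$. Let $S$ be a Gromov limit of such curves as
$y\to\infty$.

The almost complex structure is integrable near $D$, so we may contract
$C$, $\ell_1$, $\ell_2$ in turn. The curve $\ell_3$ becomes a cuspidal
curve of square $3$, whose total transform is
$6C+3\ell_1+2\ell_2+\ell_3$, in class $G$. The points $y$ converge to
the cusp, so the image of $S$ has multiplicity at least $2$ there. If
$S$ did not contain $\ell_3$, we would get $G^2\geq4$, which is false.
So $S$ contains $\ell_3$. By the first three inequalities in
\eqref{ineq}, it then contains $6C+3\ell_1+2\ell_2+\ell_3$, and by area
it equals this divisor.

Hence for large $|y|$ the curve $S_y$ lies in the region where $J=J_0$.
Its image in $\C P^2$ is an algebraic sextic missing $O$, and the
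formula is \eqref{menelaus}.
\end{proof}

This proves (I): choose $x_\infty$ beyond the vertical walls, and then
$y_\infty$ beyond the graphs and beyond $Z$.

\subsection{Sliding two points}
Let $K=\{|x|\leq R,\ |y|\leq R'\}$. Choose $R$ so large that the
vertical walls lie in $|x|<R$ and that Lemma \ref{L:infinity} applies
near the points of $Z$ with $|x|=R$. Near those points we may assume
that $x\neq y$ and $(b_s,y)\in Y_0^4$, and $Z$ is a smooth graph over
$(s,x)$ cut out transversely. Then choose $R'$ so large that only
vertical walls meet $\{|x|\leq R,\ |y|=R'\}$. These properties survive
small perturbations of $b_s$.

Perturb as in Lemma \ref{L:generic}. Then no point of $[0,1]\times K$
has three inner curves, and the set $\Sigma$ of points with two inner
curves has Hausdorff dimension at most $1$. In particular the vertical
walls are pairwise disjoint.

\begin{lemma}\label{L:crossing}
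At a point of $Z\cap Z'$ in $[0,1]\times K$, both $(b_s,x)$ and
$(b_s,y)$ lie in $Y_0^4$.
\end{lemma}
\begin{proof}
The inner curves at this point span a lattice of rank at most $2$. It
contains $\theta'=G-2E_4-E_5$, because the point lies on $Z'$. If
$x\neq y$ it contains $\theta$ by symmetry. If $x=y$ it contains
$E_4-E_5$, and hence again $\theta=\theta'+E_4-E_5$. The only roots in
the plane of $\theta$ and $\theta'$ are $\pm\theta$, $\pm\theta'$ and
$\pm(E_4-E_5)$, and none of them is orthogonal to $E_4$ or to $E_5$. But
an inner curve for $(b_s,x)$ or $(b_s,y)$ would give such a root.
\end{proof}

\begin{lemma}\label{L:box}
Let $s^*<1$ and $z^*\in K$. There is a convex open neighbourhood $N$ of
$z^*$ in $K$ with the following property. For all small $\epsilon>0$,
the intersection of $U$ with the box $[s^*,s^*+\epsilon)\times N$ and
its slice at $s^*$ are connected, and the inclusion of the slice is
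surjective on $\pi_1$.
\end{lemma}
\begin{proof}
Put $I=[s^*,s^*+\epsilon)$. We first find real linear coordinates in
which $N=\Delta\times\Delta'$, with $\Delta,\Delta'$ convex planar sets,
and in which the forbidden set in the box consists of
\begin{enumerate}
\item[(a)] at most one wall of the form $\ell\times\Delta'$, where
$\ell\subset I\times\Delta$ is the graph of a continuous map from $I$ to
the interior of $\Delta$;
\item[(b)] finitely many graphs of continuous maps from $I\times\Delta$
to a small disc inside $\Delta'$, which away from the wall (a) meet one
another only in points of $\Sigma$.
\end{enumerate}

If $(s^*,z^*)\notin Z$, use the coordinates $(x,y)$. Where two graphs
meet away from the vertical walls, there are two inner curves $A-E_5$
and $A'-E_5$. If $(s^*,z^*)\in Z$ and $z^*\in\partial K$, then $|x|=R$
and $Z$ is one more graph in the same coordinates. Near such a point $Z$
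carries an inner curve in class $\theta$, so it meets the other graphs
only in $\Sigma$. If $z^*$ is an interior point and
$(s^*,z^*)\in Z\setminus Z'$, use the coordinates $(y,x)$ and the
symmetry.

There remain the interior points of $Z\cap Z'$. By Lemmas
\ref{L:crossing} and \ref{L:line}, no vertical wall passes through such
a point, and nearby $Z$ and all the graphs are smooth and transverse to
the slices. Choose the direction of $\Delta'$ to be a real plane
transverse to all of them. Again they meet only in $\Sigma$. For $Z$
this is seen as before where $x\neq y$. A point of $Z$ with $x=y$ lies
on the two graphs given by $E_4$ and $G-2E_4$.

Now let $V=(I\times\Delta)\setminus\ell$, and let $V'\subset V$ be the
open set over which the graphs (b) are disjoint. The complement of $V'$
in the $3$-manifold $V$ has Hausdorff dimension at most $1$. So $V'$ is
connected and meets the slice $s=s^*$, where we put the base point, and
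every loop in our part of $U$ can be perturbed to lie over $V'$. Over
$V'$ we have a bundle of punctured discs. A point of $\Delta'$ missed by
all the graphs gives a section which extends over $V$. Hence the
fundamental group is generated by that of one fibre in the slice and by
that of the section over $V$. The latter is also generated in the
slice, since $V$ is a product. Connectedness holds because the walls
have codimension $2$.
\end{proof}

\begin{proof}[Proof of \textup{(II)} for $m=2$]
Consider the connected covering of $U$ associated to the image of
$\pi_1(U_0)$. It has a section over $U_0$, and we must extend this
section over $U$. Let $s^*$ be the supremum of those $s$ for which it
extends over $U\cap([0,s]\times K)$. It extends over
$U\cap([0,s^*]\times K)$, since $U$ is open in $[0,1]\times K$.

Suppose $s^*<1$. Cover $\{s^*\}\times K$ by finitely many boxes as in
Lemma \ref{L:box}, with a common $\epsilon$. The section extends from
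the slice $s^*$ over the part of $U$ in each box. A non-empty
intersection of two boxes is convex and open in
$[s^*,1]\times K$, so its intersection with $U$ is connected and meets
the slice. The extensions therefore agree, which contradicts the choice
of $s^*$. This completes the proof of Theorem \ref{T:loops}.
\end{proof}

\section{Rulings}\label{S:rulings}

\subsection{Straightening intersections}
The next lemma is standard; compare \cite{Evans}.

\begin{lemma}\label{L:straighten}
Let $D'$ be a union of symplectic surfaces in a symplectic $4$-manifold.
Consider disjoint unions $S$ of labelled symplectic spheres which meet
$D'$ transversely and positively at smooth points.
\begin{enumerate}
\item $S$ can be isotoped through such unions so as to have any
prescribed germ of this kind along $D'$, provided that the intersection
points lie on the same components.
\item Let $S_s$ be a path of such unions, where $S_0$ and $S_1$ agree
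near $D'$. Suppose that the intersection points trace out a contractible
loop of configurations in the smooth part of $D'$. Then the path is
homotopic, relative to its ends, to one which is constant near $D'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Hamiltonian diffeomorphisms preserving $D'$ move the intersection points
arbitrarily, also in families. So we may assume that the points are
fixed. In Darboux coordinates with $D'=\{w=0\}$, the surface is a graph
$z=h(w)$ with $\det dh>-1$. A cut-off at a small scale makes $h$ linear
near $0$. The linear maps with $\det>-1$ form a star-shaped set, and any
compact family of paths in this set is realized by letting the linear
map vary slowly with $\log|w|$.
\end{proof}

\subsection{Rulings with three singular fibres}
A \emph{full configuration} is a union
$\Xi=C\cup\Xi_1\cup\Xi_2\cup\Xi_3\subset X$, where $\Xi_i$ consists of
$\ell_i$ and of spheres in the classes $E_{i,j}$. We allow $E_{1,1}$ to
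be replaced by $E_{1,1}-E_{1,2}$. Each $\Xi_i$ supports the class $f$
with positive multiplicities, and the components of $\Xi$ span
$H_2(X;\Q)$. A \emph{ruling} is a continuous retraction $X\to C$ which
has the $\Xi_i$ as fibres and is a smooth $S^2$-bundle elsewhere.

\begin{lemma}\label{L:ruling}
Let $J$ be admissible and let $\Xi$ be a holomorphic full configuration.
\begin{enumerate}
\item The $J$-spheres in class $f$ are the smooth fibres of a ruling
$\pi_J$, which depends smoothly on $J$.
\item Let $J'$ be a second such structure, and let $h$ identify
neighbourhoods of the two configurations, matching $J$ with $J'$ and
restricting to the identity near $D$. Then $\pi_{J'}$ can be modified
near $C$ so as to equal $\pi_J\circ h^{-1}$ near the whole
configuration, keeping its fibres symplectic for a given taming form.
This can be done in compact families, with no change where the two
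already agree.
\end{enumerate}
\end{lemma}
\begin{proof}
The class $f$ is non-negative on all curves, being supported on each of
the disjoint sets $\Xi_i$. Take a cycle in class $f$ through a point
outside the $\Xi_i$, and let $Z$ be the component through that point.
Then $Z\cdot f=0$, so $Z$ is disjoint from all the $\Xi_i$. Hence
$Z=(Z\cdot C)f$ in homology, and $Z$ is the whole cycle. It is an
embedded sphere meeting $C$ once. Automatic transversality gives (1).

By Gromov compactness, the fibres through points of $C$ close to $\Xi_i$
lie close to $\Xi_i$. So the two rulings in (2) agree near the singular
fibres. Along the rest of $C$ their differentials are complex linear
projections onto $TC$. Interpolate between the two maps in a thin
neighbourhood of $C$, using a cut-off which varies slowly with the
logarithm of the distance to $C$. The differential of the result is
arbitrarily close to a convex combination of these projections. So it is
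a submersion with symplectic fibres.
\end{proof}

We will combine this with Thurston's construction. Suppose that
symplectic forms $\omega'$ and $\omega''$ agree near $\Xi$, induce the
same orientation, and are positive on the smooth fibres of one ruling
$\pi'$. Let $\sigma\geq0$ be a $2$-form on $C$ which vanishes near the
three singular values and is positive on the closure of the image of
$\{\omega'\neq\omega''\}$. For large $\Lambda$, the piecewise linear
path
\begin{equation}\label{thurston}
\omega',\qquad\omega'+\Lambda\pi'^*\sigma,\qquad
\omega''+\Lambda\pi'^*\sigma,\qquad\omega''
\end{equation}
consists of symplectic forms, and this also holds in compact families.
These forms equal $\omega'$ near the $\Xi_i$. Near $C$ they tame any
$\omega'$-tame structure for which the fibres are holomorphic.

\section{ALE spaces}\label{S:ALE}

\subsection{The symplectic mapping class group}
Let $E\subset X$ be the union of the exceptional curves $E_{i,j}$. Let
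$\Conf$ be the space of configurations of distinct labelled points, two
on $\ell_1\setminus C$, $q$ on $\ell_2\setminus C$ and $r$ on
$\ell_3\setminus C$.

\begin{lemma}\label{L:fixE}
Every class in $\pi_0\Symp_c(M)$ can be multiplied by an element of
$\rho(B)$ so as to have a representative which is the identity near $E$.
\end{lemma}
\begin{proof}
Let $\phi\in\Symp_c(M)$. For $a\in H_2(X)$ we have $\phi_*a-a\in Q$. As
$H_2(X)\to Q^*$ is surjective, $\phi$ acts trivially on $Q^*/Q$. An
isometry of an $ADE$ root lattice with this property lies in $W$. So we
may assume that $\phi$ acts trivially on $H_2(X)$.

Join $J_0$ to $\phi_*J_0$ by $\omega$-tame structures equal to $J_0$
near $D$. They have no inner curves, as $\omega$ is exact on $M$. Lemma
\ref{L:exceptional} gives a path of unions of symplectic spheres from
$E$ to $\phi(E)$, whose intersections with $D$ trace out a loop in
$\Conf$.

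The map $\pi_1(T)\to\pi_1(\Conf)$ is surjective, since $T$ contains the
complement of a hypersurface. Choose a loop $t(s)$ in $T$ which maps to
the inverse of our loop. Let $\nu_s$ be its Moser isotopy, and
$\psi=\nu_1^{-1}$. The images of the exceptional curves of $X_{t(s)}$
under $\nu_s^{-1}\kappa_{t(s)}^{-1}$ form a path of $\omega$-symplectic
spheres from $E$ to $\psi(E)$. Their intersections with $D$ trace out a
loop homotopic to $t(s)$, because $\kappa_t$ is defined on a
contractible set. Apply $\phi$ to this path and concatenate. We obtain a
path from $E$ to $\phi\psi(E)$ whose loop in $\Conf$ is contractible.

By Lemma \ref{L:straighten} we may take the path to be constant near
$D$. By symplectic isotopy extension, $\phi\psi$ is then isotopic in
$\Symp_c(M)$ to a map preserving each $E_{i,j}$. On the disc
$E_{i,j}\setminus D$ this map has compact support, so it is isotopic to
the identity by Smale's theorem that $\mathrm{Diff}_c(\R^2)$ is
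contractible \cite{Smale}. Its normal derivative is null-homotopic
because $\pi_2(SL_2(\R))=0$. Moser's argument now makes it the identity
near $E$. Finally, $[\psi]\in\rho(B)$ by Lemma \ref{L:milnor}.
\end{proof}

\begin{theorem}\label{T:surjective}
In types $D$ and $E$, the homomorphism $\rho$ is surjective.
\end{theorem}
\begin{proof}
By Lemma \ref{L:fixE} it suffices to consider a symplectomorphism $\phi$
which is the identity near the full configuration $\Xi=D\cup E$. Join
$J_0$ to $\phi_*J_0$ by $\omega$-tame structures $J_s$ equal to $J_0$
near $\Xi$. Let $\pi$ be the algebraic ruling of $X$. Lemma
\ref{L:ruling} gives rulings $\pi_s$ with symplectic fibres, equal to
$\pi$ near $\Xi$, with $\pi_0=\pi$ and $\pi_1=\pi\circ\phi^{-1}$.

Choose a smooth isotopy $\phi_s$, starting at the identity and equal to
the identity near $\Xi$, with $\pi_s\circ\phi_s=\pi$. The map
$\phi^{-1}\phi_1$ preserves every fibre of $\pi$, so by Smale's theorem
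we can arrange that $\phi_1=\phi$. Then $\phi_s^*J_s$ is a loop of
structures equal to $J_0$ near $\Xi$. It is tamed by the loop
$\phi_s^*\omega$ in $\mathcal S$, whose monodromy is $[\phi]$.

The forms $\phi_s^*\omega$ are positive on the fibres of $\pi$. So
\eqref{thurston} contracts this loop through symplectic forms which tame
$J_0$ near $\Xi$ and equal $\omega$ near $E$. Consequently the loop
$\phi_s^*J_s$ bounds a disc of tamed structures equal to $J_0$ near
$\Xi$. These structures descend to $F$, and they are tamed there. Indeed,
near each blow-up point the push-forward of the taming form is
K\"ahler with a potential tending to $-\infty$, and we replace this
potential by its regularized maximum with $|z|^2-c$, for large $c$.

Thus $\phi_s^*J_s$ defines a loop $\gamma$ in $Y_0$, with $t=t^0$ fixed,
whose projection to $\J$ is contractible, and $\mu(\gamma)=[\phi]$. By
Theorem \ref{T:loops}, $\gamma$ is homotopic to an algebraic loop. Hence
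$[\phi]\in\rho(B)$.
\end{proof}

\subsection{Transitivity on Lagrangian spheres}
We need the following relative version of ``deformation implies
isotopy''.

\begin{theorem}[McDuff--Opshtein {\cite[Corollary 1.2.13]{MO}}]\label{T:MO}
Let $S$ be a union of embedded symplectic surfaces, meeting transversely
and orthogonally, in a rational symplectic $4$-manifold. Suppose that
two cohomologous symplectic forms agree near $S$, and are joined by a
path of symplectic forms which are non-degenerate on $S$. Then one is
the pull-back of the other by a diffeomorphism compactly supported in
the complement of $S$.
\end{theorem}

\begin{proposition}\label{P:transitive}
$\Symp_c(M)$ acts transitively on the Lagrangian spheres in $M$.
\end{proposition}
\begin{proof}
Let $L',L''$ be Lagrangian spheres, with orientations. Their classes are
roots, so after applying elements of $\rho(B)$ we may assume that both
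equal $\alpha=E_{1,1}-E_{1,2}$. Choose Weinstein charts for both, defined
on the same disc bundle $D_\epsilon T^*S^2$ and respecting the
orientations of the spheres. Let $h$ be the transition map between the
charts, extended by the identity near $D$.

Let $\eta$ be a closed $SO(3)$-invariant form on $D_\epsilon T^*S^2$
which is the pull-back of the area form near the zero section and
vanishes near the boundary. For small $c>0$ the form
$\omega_{\mathrm{can}}+c\eta$ is symplectic, and so is the zero section
(compare \cite[Section 1]{Seidel3}). An invariant symplectic form on
$SO(3)\times(\text{interval})$ is determined by the range of the norm of
its moment map. Hence for some $\delta>0$ there is a symplectomorphism
$$j:(\{0<|p|\leq\epsilon\},\omega_{\mathrm{can}}+c\eta)\to
(\{\delta<|p|\leq\epsilon\},\omega_{\mathrm{can}})$$
equal to the identity near $|p|=\epsilon$. Inserting $c\eta$ in the two
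charts gives forms $\omega'$ and $\omega''$ on $X$. They have the same
class $[\omega]-c'\,\mathrm{PD}(\alpha)$, with $c'>0$.

Choose an $\omega'$-tame $J'$ for which $D$ and $L'$ are holomorphic. An
inner curve other than $L'$ would meet $\alpha$ non-negatively, and so
could not have positive area. By Lemma \ref{L:exceptional}, $D\cup L'$
extends to a holomorphic full configuration $\Xi'$. In the same way
$D\cup L''$ extends to an $\omega''$-symplectic full configuration
$\Xi''$. By Lemma \ref{L:straighten} we may assume that $h$ matches
$\Xi'$ with $\Xi''$ near $D\cup L'$. Corresponding exceptional spheres
have equal areas and equal squares. So by the symplectic neighbourhood
theorem, the germ of $h$ along $D\cup L'$ extends to a symplectomorphism
between neighbourhoods of $\Xi'$ and $\Xi''$. Extend $h_*J'$ to an
$\omega''$-tame structure.

Lemma \ref{L:ruling} gives rulings $\pi',\pi''$, with symplectic fibres
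for $\omega',\omega''$ respectively, which correspond under $h$ near the
configurations. By Smale's theorem, the germ of $h$ extends to a
diffeomorphism $\Psi$ of $X$ with $\pi''\circ\Psi=\pi'$. The forms
$\omega'$ and $\Psi^*\omega''$ agree near $\Xi'$, so they are
cohomologous. They are joined by the path \eqref{thurston}, which is
non-degenerate on $D\cup L'$. Theorem \ref{T:MO} therefore yields a
symplectomorphism $(X,\omega')\to(X,\omega'')$ which equals $h$ near
$D\cup L'$.

Remove $L'$ and $L''$, and apply $j$ in both charts. We obtain an
$\omega$-symplectomorphism between the complements of the two closed
disc bundles of radius $\delta$. It equals $h$ near their boundaries, so
it extends by $h$ to an element of $\Symp_c(M)$ taking $L'$ to $L''$.
\end{proof}

\subsection{Exact Lagrangians in ALE spaces}\label{S:final}
We now allow all $ADE$ types. Dehn twists act on objects of the derived
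Fukaya category as spherical twists \cite[Corollary 17.17]{Seidel4}.
Brav and Thomas \cite[Theorem 3.1 and its proof]{BT} show that for an
$ADE$ configuration of $2$-spherical objects, a braid is determined by
the image of their direct sum under the corresponding product of
twists. In particular $\rho$ is injective. Theorem \ref{T:surjective},
together with \cite{Evans,Wu} in type $A$, now gives the following.

\begin{theorem}\label{T:iso}
For every ALE space, $\rho:B\to\pi_0\Symp_c(\widehat M)$ is an
isomorphism.
\end{theorem}

Write $\simeq$ for Hamiltonian isotopy. The next argument is the
decomposition into ribbons familiar from the theory of Artin groups
\cite{Paris}.

\begin{lemma}\label{L:ribbon}
If $\beta\in B$ and $\beta\sigma_i=\sigma_j\beta$, then
$\rho(\beta)(L_i)\simeq L_j$.
\end{lemma}
\begin{proof}
First let $\beta$ be positive, and use induction on its length. If
$\beta=1$ then $i=j$. Otherwise write $\beta=\beta'\sigma_k$. If $k=i$,
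or if $k$ is not adjacent to $i$, then $\tau_{L_k}(L_i)\simeq L_i$ and
$\beta'\sigma_i=\sigma_j\beta'$, so we are done by induction.

Let $k$ be adjacent to $i$. The positive braid
$\beta\sigma_i=\sigma_j\beta$ is right divisible by $\sigma_i$ and by
$\sigma_k$, hence by $\sigma_i\sigma_k\sigma_i$ \cite{BS}. So
$\beta=\beta''\sigma_i\sigma_k$ with $\beta''$ positive, and the braid
relation gives $\beta''\sigma_k=\sigma_j\beta''$. Since
$\tau_{L_i}\tau_{L_k}(L_i)\simeq L_k$ \cite[Appendix]{Seidel2}, the
induction applies again.

A general $\beta$ becomes positive after multiplication by a power of
the square of the Garside element \cite{BS}. That square is positive and
central, so by the first case it preserves the class of each $L_i$.
\end{proof}

\begin{theorem}\label{T:main}
Every closed exact Lagrangian $L$ in an ALE space is Hamiltonian
isotopic to $\rho(\beta)(L_1)$ for some $\beta\in B$. The map
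$L\mapsto\rho^{-1}(\tau_L)$ is a bijection from the Hamiltonian isotopy
classes of such $L$ to the conjugacy class of $\sigma_1$.
\end{theorem}
\begin{proof}
By Ritter's theorem \cite{Ritter}, $L$ is a sphere. In type $A$ the first
claim is Wu's theorem \cite{Wu}. In types $D$ and $E$, Proposition
\ref{P:transitive} gives $L=\phi(L_1)$ with
$\phi\in\Symp_c(\widehat M)$, and $\phi$ is isotopic to some
$\rho(\beta)$ by Theorem \ref{T:iso}. The isotopy is Hamiltonian because
$H^1_c(\widehat M;\R)=0$.

The Dehn twist in $\rho(\beta)(L_1)$ is $\rho(\beta\sigma_1\beta^{-1})$,
so the map is onto the conjugacy class. If
$\beta\sigma_1\beta^{-1}=\beta'\sigma_1\beta'^{-1}$, then
$\beta^{-1}\beta'$ commutes with $\sigma_1$, and Lemma \ref{L:ribbon}
gives $\rho(\beta)(L_1)\simeq\rho(\beta')(L_1)$.
\end{proof}

\begin{corollary}
Two closed exact Lagrangians in an ALE space are Hamiltonian isotopic if
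and only if they are isomorphic, up to shift, in the Fukaya category.
\end{corollary}
\begin{proof}
Hamiltonian isotopic Lagrangians are isomorphic up to shift. Conversely,
if $L$ and $L'$ are isomorphic up to shift, their spherical twists send
$\bigoplus L_i$ to isomorphic objects. By \cite{BT} the braids
$\rho^{-1}(\tau_L)$ and $\rho^{-1}(\tau_{L'})$ are equal, so
$L\simeq L'$ by Theorem \ref{T:main}.
\end{proof}

\end{document}
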